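\documentclass[a4paper]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cc}{\leftrightarrow}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\id}{\mathbf{1}}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}

\title{An infrared bound for real $q\geq 2$ and absence of critical percolation\\ for the free random-cluster model on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The random-cluster model is not reflection positive unless its cluster weight $q$ is an integer, and the infrared bound has accordingly been restricted to integer $q$. In this article, we prove an infrared bound, averaged over hyperplanes, for every real $q\geq 2$ and every external field $h\geq 0$. The proof uses only reflection symmetry and the FKG inequality. We deduce that in zero field and in dimension $d\geq 3$, the free measure has no infinite cluster at the critical point. Together with recent results for $1\leq q<2$ and the planar theory, this settles the conjecture that $\theta^0(p_c,q)=0$ for all $q\geq 1$ and $d\geq 2$. In particular, the percolation probability jumps at $p_c$ if and only if there is latent heat. Finally, we extend the result to general reflection symmetric couplings and to the whole Kert\'esz line of a field which favours at least two colours.
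\end{abstract}

\section{Introduction}

The phase transition of the random-cluster model \cite{Gri06} can be called discontinuous in a geometric sense, meaning that the percolation probability jumps, or in a thermodynamic sense, meaning that the pressure is not differentiable. In their study of the Kert\'esz line \cite{Ker}, Hansen and Klausen \cite[Section 5]{HK} recall that a thermodynamic discontinuity forces a geometric one, and they observe that the converse contains the problem of showing that critical Bernoulli percolation has no infinite cluster.

Behind the converse lies a statement about the free measure. Write $\theta^0$ and $\theta^1$ for the percolation probabilities of the free and the wired measure in zero field. The function $\theta^0$ is left-continuous except possibly at $p_c$ (see \cite[Section 5.2]{Gri06}), and it has long been expected that
\begin{equation}\label{eq:conj}
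\theta^0(p_c(q),q)=0\qquad\text{for all } q\geq 1 \text{ and } d\geq 2,
\end{equation}
whatever the order of the transition.

In the plane, \eqref{eq:conj} follows from duality and the identification of the critical point \cite{Gri06,BD12}. In dimension $d\geq3$, it is known for large $q$ by Pirogov--Sinai theory \cite{LMMRS}. For integer $q\geq2$, it is a consequence of the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS}, see \cite{ADS,DC17}. That argument is confined to integers, since Biskup \cite{Bis} showed that reflection positivity fails for all other $q$. The case $q=1$ was settled in 2026 by a proof \cite{Led} of an inequality conjectured by Kozma and Nitzan \cite{KN}, and Wu and Yang \cite{WY1} have given a second proof. The Kozma--Nitzan inequality has been extended to all $q\geq 1$ by Jiang, Lang and Sun \cite{JLS}, but the deduction of \eqref{eq:conj} from it in \cite{KN} uses independence. Most recently, Wu and Yang \cite{WY2} proved that $\theta^1(p_c,q)=0$ for $1<q<2$. This stronger statement is false for large $q$, and in high dimension it is expected to be false for every $q>2$. What remained of \eqref{eq:conj} was the case of non-integer $q>2$ below the Pirogov--Sinai regime.

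\subsection*{Organisation of the paper and main results}

We use the parametrisation of \cite{HK}. Edges of $\Z^d$ have parameter $p=1-\exp(-\frac{q}{q-1}\beta)$, and each vertex is joined to a ghost vertex $\gh$ by an edge with parameter $1-\exp(-\frac q{q-1}h)$. The free and wired infinite-volume measures are denoted by $\phi^0_{p,q,h}$ and $\phi^1_{p,q,h}$. Clusters and the symbol $\cc$ always refer to the edges of $\Z^d$. We set $\Lambda_L=[-L,L]^d\cap\Z^d$ and write $p_c$ for the critical point at $h=0$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\geq3$ and let $q\geq2$ be real. Then $\theta^0(p_c,q)=0$. Moreover, there is a constant $C=C(d,q)$ such that for all $L\geq2$,
\[
\sum_{x\in\Lambda_L}\phi^0_{p_c,q,0}[0\cc x]\leq CL^2
\qquad\text{and}\qquad
\phi^0_{p_c,q,0}[0\cc\partial\Lambda_L]\leq \frac{C}{(\log L)^{(d-2)/2}}.
\]
\end{theorem}

This completes the proof of \eqref{eq:conj} and answers the question of \cite{HK} in zero field.

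\begin{corollary}\label{cor:main}
Let $d\geq2$, $q\geq1$ and $h=0$. Then $\theta^0(p_c,q)=0$, and the following are equivalent:
\begin{enumerate}
\item[$i)$] $\theta^1(p_c,q)>0$.
\item[$ii)$] $\phi^0_{p_c,q,0}\neq\phi^1_{p_c,q,0}$.
\item[$iii)$] The pressure is not differentiable in $p$ at $p_c$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $d=2$, the free measure does not percolate at the self-dual point \cite[Theorem 6.17]{Gri06}, which equals $p_c$ \cite{BD12}. For $d\geq3$, we have $\theta^1(p_c,q)=0$ if $q=1$ by \cite[Corollary 1.2]{WY1} and if $1<q<2$ by \cite[Theorem 1.1]{WY2}. Theorem \ref{thm:main} covers $q\geq2$. Hence $\theta^0(p_c,q)=0$ in all cases, and so $i)$ implies $ii)$. That $ii)$ implies $i)$ and is equivalent to $iii)$ is classical \cite[Theorems 5.33 and 4.63]{Gri06}.
\end{proof}

Theorem \ref{thm:main} is deduced from an infrared bound which holds at all temperatures and in any field. Let $A_x$ be the event that the cluster of $x$ is joined to $\gh$ by an open edge. Under $\phi^1_{p,q,h}$, we also regard infinite clusters as joined to $\gh$. For $b\in\{0,1\}$ and $\phi=\phi^b_{p,q,h}$, define
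\begin{equation}\label{eq:G}
G(x,y)=\phi[\{x\cc y\}\setminus A_x]+(q-1)\big(\phi[A_x\cap A_y]-\phi[A_x]\phi[A_y]\big).
\end{equation}
For integer $q$, this is $q-1$ times the truncated two-point function of the Potts spins in the direction of the field. For $h=0$ and $b=0$, it is $\phi[x\cc y]$. We write points of $\Z^d$ as $(t,y)\in\Z\times\Z^{d-1}$. Given a finitely supported $f:\Z^{d-1}\to\mathbb R$, we let $f_t$ be the function on $\Z^d$ which equals $f(y)$ at $(t,y)$ and vanishes off the layer $\{t\}\times\Z^{d-1}$.

\begin{theorem}\label{thm:IR}
Let $d\geq2$, $q\geq2$, $\beta>0$, $h\geq0$ and $b\in\{0,1\}$.
\begin{enumerate}
\item[$i)$] For every finitely supported $f\geq0$ and every $t\geq1$, the function $u=f_t-f_0$ satisfies
\[
\sum_{x,x'\in\Z^d}u(x)u(x')G(x,x')\leq\frac{q}{\beta}\,t\,\|f\|_2^2 .
\]
For $f$ of arbitrary sign, the same holds with $2q$ in place of $q$.
\item[$ii)$] Suppose that $d\geq3$ and that $h>0$, $b=1$ or $p\leq p_c$. Then, with $C_d=2^{d+4}d^2$,
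\[
\sum_{x\in\Lambda_L}G(0,x)\leq C_d\,\frac q\beta\,L^2\qquad\text{for all }L\geq1.
\]
\end{enumerate}
\end{theorem}

For comparison, when $q$ is an integer and $h=0$, the bound of \cite{FSS} gives $i)$ in periodic states with the constant $(q-1)/\beta$. Thus we lose only a factor $q/(q-1)$ on non-negative test functions. Some lower bound on $q$ appears to be necessary, since simulations \cite{WZZGD} indicate that the sum in $ii)$ grows faster than $L^2$ for critical Bernoulli percolation on $\Z^3$.

The proof rests on the following observation. Reflection positivity asks that every function be positively correlated with its mirror image. For \emph{increasing} functions, this follows from the FKG inequality, and it continues to hold after conditioning on the plane of reflection. The model has an observable to which this applies: colour each cluster red with probability $1/q$ and record the set of red vertices. Its law satisfies the FKG lattice condition as soon as $q-1\geq1$, a fact which goes back to H\"aggstr\"om \cite{Hag}. We recall it in Section \ref{sec:prelim}. In Section \ref{sec:reflection}, we prove two reflection inequalities, and in Section \ref{sec:IR}, we show that they combine into a recursion in $t$ which gives Theorem \ref{thm:IR}. Theorem \ref{thm:main} is proved in Section \ref{sec:critical}.

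The argument does not depend on the couplings being nearest-neighbour, and in Section \ref{sec:general}, we extend it accordingly. Let $J:\Z^d\to[0,\infty)$ be summable and invariant under each reflection $x_i\mapsto-x_i$, and suppose that $J(e_i)>0$ for all $i$. For real $1\leq r\leq q$ and $h\geq0$, give a set $\omega$ of pairs of vertices in a box the weight
\begin{equation}\label{eq:general}
\prod_{\{x,y\}\in\omega}\big(e^{\beta J(x-y)}-1\big)\prod_{\text{clusters }C}w(|C|),\qquad w(s)=r+(q-r)e^{-hs}.
\end{equation}
For integer $q$ and $r$, this represents the Potts model in a field which favours $r$ colours equally \cite{BBCK}. Up to a rescaling of $\beta$ and $h$, the model of \cite{HK} is the nearest-neighbour case with $r=1$, while $r=q-1$ corresponds to a field of the opposite sign. Let $\psi_{\beta,h}$ be the free infinite-volume limit, and define its Kert\'esz line by $\beta_c(h)=\inf\{\beta\mid\psi_{\beta,h}[0\cc\infty]>0\}$.

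\begin{theorem}\label{thm:general}
Let $d\geq3$ and $2\leq r\leq q$, and let $J$ be as above. Then $\psi_{\beta_c(h),h}[0\cc\infty]=0$ for every $h\geq0$.
\end{theorem}

At $h=0$, this says for instance that the free three-state Potts model with any such coupling has no long-range order at $\beta_c$, whether or not the coupling is reflection positive. We do not settle the case $r=1$, $h>0$, that is, continuity along the Kert\'esz line of \cite{HK} itself. This and other open questions are discussed in Section \ref{sec:outlook}.

\section{Preliminaries}\label{sec:prelim}

\subsection*{The random-cluster model}

Consider a finite graph with vertex set $V\cup\{\gh\}$, edge set $E$ and couplings $K_e\geq0$. Its random-cluster measure gives $\omega\subseteq E$ a probability proportional to
\[
q^{\kappa(\omega)}\prod_{e\in\omega}(e^{K_e}-1),
\]
where $\kappa(\omega)$ is the number of connected components of $(V\cup\{\gh\},\omega)$.

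By a \emph{box}, we mean a product of $d$ finite intervals of $\Z$. For a box $\Lambda$, let $E(\Lambda)$ be the set of nearest-neighbour edges with both end-points in $\Lambda$. The measure $\phi^0_\Lambda$ has coupling
\[
K=\frac{q}{q-1}\beta
\]
on $E(\Lambda)$ and coupling $\frac q{q-1}h$ on the ghost edges. For $\phi^1_\Lambda$, we add the edges leaving $\Lambda$, with coupling $K$ and with their outer end-points identified with $\gh$. Finally, $\partial\Lambda_m=\Lambda_m\setminus\Lambda_{m-1}$.

We use the following standard facts, valid for $q\geq1$ (see \cite{Gri06,DC17}, and \cite{BBCK} for the field).
\begin{itemize}
\item The measures are positively associated, and they increase stochastically with the couplings. Given the states of the other edges, the law of the edges of $\phi^b_\Lambda$ inside a larger system dominates $\phi^0_\Lambda$ and is dominated by $\phi^1_\Lambda$.
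\item Given all other edges, an edge with parameter $p_e$ is open with probability at least $p_e/(p_e+q(1-p_e))$. We refer to this as insertion tolerance.
\item As $\Lambda\uparrow\Z^d$, the measures $\phi^b_\Lambda$ converge to a translation invariant measure $\phi^b=\phi^b_{p,q,h}$. On increasing local events, the convergence is increasing for $b=0$ and decreasing for $b=1$.
\item We have $0<p_c<1$, and for $h=0$ and $p<p_c$, all clusters are finite under both measures.
\end{itemize}

Both limits are mixing. Indeed, let $A$ and $B$ be local events, increasing if $b=1$ and decreasing if $b=0$, and let $\Lambda$ be a box containing the support of $A$. For all distant translates $B'$ of $B$, the facts above give $\phi^b[A]\phi^b[B]\leq\phi^b[A\cap B']\leq\phi^b_\Lambda[A]\phi^b[B]$, and we may let $\Lambda\uparrow\Z^d$.

Let $G_\Lambda$ be defined by \eqref{eq:G} with $\phi=\phi^b_\Lambda$, where $A_x$ is now the event that $x$ is connected to $\gh$ in the finite graph.

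\begin{lemma}\label{lem:limit}
As $\Lambda\uparrow\Z^d$, we have $\phi^b_\Lambda[A_x]\to\phi^b[A_x]$ and $G_\Lambda(x,y)\to G(x,y)$.
\end{lemma}

\begin{proof}
The quantity \eqref{eq:G} is a polynomial in the probabilities of the increasing events $A_x$, $A_y$, $A_x\cap A_y$ and $\{x\cc y\}\cup(A_x\cap A_y)$. Let $B$ be one of these, and let $B^\Lambda$ be its version in the finite graph defining $\phi^b_\Lambda$. If $b=0$, then $B^\Lambda\uparrow B$, and for $\Delta\subseteq\Lambda$,
\[
\phi^0_\Lambda[B^\Delta]\leq\phi^0_\Lambda[B^\Lambda]\leq\phi^0[B].
\]
Let $\Lambda\uparrow\Z^d$ and then $\Delta\uparrow\Z^d$. If $b=1$, then $B^\Lambda\downarrow B$ and both inequalities are reversed.
\end{proof}

\subsection*{The red vertices}

A strictly positive function $M$ on $\{0,1\}^V$ is \emph{log-supermodular} if $M(n\vee n')M(n\wedge n')\geq M(n)M(n')$ for all $n,n'$. Equivalently, the ratio by which $M$ changes when one coordinate is raised is an increasing function of the other coordinates. This property is preserved under products, under fixing coordinates and under the map $n\mapsto1-n$. It holds for $\exp(an_x)$ when $a\in\mathbb R$ and for $\exp(an_xn_y)$ when $a\geq0$. The FKG inequality \cite{FKG} states that increasing functions are positively correlated under a log-supermodular probability measure.

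Given $\omega$, colour the component of $\gh$ red. Colour every other component, independently, red with probability $1/q$ and blue otherwise. Let $n_x$ be the indicator that $x$ is red. This is the colouring of Chayes and Machta \cite{CM}, and the law of $n$ is a fuzzy Potts model in the sense of \cite{Hag}. Given $\omega$, the variable $n_x$ has mean $\frac1q+\frac{q-1}{q}\id_{A_x}$, and the covariance of $n_x$ and $n_y$ is $\frac{q-1}{q^2}\id_{\{x\cc y\}\setminus A_x}$. Hence, when $\omega\sim\phi^b_\Lambda$,
\begin{equation}\label{eq:cov}
\E[n_x]=\frac1q+\frac{q-1}{q}\phi^b_\Lambda[A_x],\qquad \Cov(n_x,n_y)=\frac{q-1}{q^2}G_\Lambda(x,y).
\end{equation}

The next lemma is the only place where we use that $q\geq2$. It is essentially the argument of \cite{Hag}, and we include the proof since we need the explicit form of the weights.

\begin{lemma}\label{lem:red}
Let $q\geq2$. On any finite graph as above, the law of $n\in\{0,1\}^V$ is proportional to
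\[
\exp\Big(\sum_{e=xy\in E}K_en_xn_y\Big)\,M(n),
\]
where $n_\gh=1$ and $M$ is log-supermodular.
\end{lemma}

\begin{proof}
Apart from the component of $\gh$, whose weight is a constant, a red component has weight $q\cdot\frac1q=1$ and a blue one has weight $q-1$. Given $n$, all edges between the two colours must be closed. Summing over the edges with two red end-points gives the exponential factor. Summing over the edges with two blue end-points gives $M(n)=W(\{x\mid n_x=0\})$. Here, $W(U)$ is the partition function of the random-cluster model with cluster weight $q-1$ on the graph induced by $U\subseteq V$, and $W(\emptyset)=1$.

Let $\nu_U$ be the corresponding measure. For $x\notin U$, the configurations on $U\cup\{x\}$ in which $x$ is isolated have total weight $(q-1)W(U)$. Therefore,
\begin{equation}\label{eq:increment}
\frac{W(U\cup\{x\})}{W(U)}=\frac{q-1}{\nu_{U\cup\{x\}}[x\text{ is isolated}]}.
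\end{equation}
Since $q-1\geq1$, the measure $\nu_{U\cup\{x\}}$ increases stochastically with $U$, absent edges being regarded as closed. Thus \eqref{eq:increment} is increasing in $U$. Hence $W$ is log-supermodular, and so is $M$.
\end{proof}

\section{Reflection inequalities}\label{sec:reflection}

The following lemma is our substitute for reflection positivity.

\begin{lemma}\label{lem:reflection}
Let $n$ be a random element of $\{0,1\}^V$, let $\vartheta$ be an involution of $V$ and let $\zeta$ be a further random variable. Suppose that the conditional law of $n$ given $\zeta$ is invariant under $\vartheta$ and positively associated. Let $F$ be an increasing function of $n$ and put $F^\vartheta(n)=F(n\circ\vartheta)$. Then, for every square-integrable function $Y$ of $\zeta$,
\[
\E\big[(F-F^\vartheta)^2\big]\leq2\,\E\big[(F-Y)^2\big].
\]
\end{lemma}

\begin{proof}
Given $\zeta$, the variables $F-Y$ and $F^\vartheta-Y$ are increasing functions of $n$ with the same law. Consequently,
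\[
\E[(F-Y)(F^\vartheta-Y)\mid\zeta]\geq\E[F-Y\mid\zeta]^2\geq0 .
\]
It remains to expand the square of $F-F^\vartheta=(F-Y)-(F^\vartheta-Y)$.
\end{proof}

\begin{definition}
Let $K>0$. A strictly positive probability measure $\mu$ on $\{0,1\}^\Lambda$, where $\Lambda$ is a box, is \textbf{$K$-ferromagnetic} if it is invariant under the $d$ coordinate reflections which preserve $\Lambda$, and the function
\[
n\mapsto\mu(n)\exp\Big(-K\sum_{xy\in E(\Lambda)}n_xn_y\Big)
\]
is log-supermodular.
\end{definition}

Such a measure is itself log-supermodular. No Markov property is assumed. By Lemma \ref{lem:red}, the red vertices of $\phi^0_\Lambda$ and $\phi^1_\Lambda$ have $K$-ferromagnetic laws when $q\geq2$.

We apply Lemma \ref{lem:reflection} with two choices of $\zeta$: a layer of sites, and a layer of auxiliary Gaussian variables placed on edges. These are the conditionings which underlie reflection positivity through sites and through edges \cite{FSS,FILS}. In that setting, they make the two halves of the system independent. Here the halves remain dependent, but the dependence has a favourable sign.

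\begin{proposition}\label{prop:finite}
Let $\mu$ be $K$-ferromagnetic on $\Lambda$ and let $f:\Z^{d-1}\to[0,\infty)$ be finitely supported. Put
\[
F_s=\sum_yf(y)n_{(s,y)},\qquad D_\Lambda(s,s')=\E\big[(F_s-F_{s'})^2\big].
\]
Let $t\geq0$, and assume that $\Lambda$ contains the supports of $f_{-t},\dots,f_{t+1}$.
\begin{enumerate}
\item[$i)$] If $\Lambda$ is invariant under $(s,y)\mapsto(-s,y)$, then
\[
D_\Lambda(-t,t)\leq2D_\Lambda(0,t).
\]
\item[$ii)$] If $\Lambda$ is invariant under $(s,y)\mapsto(1-s,y)$, then
\[
D_\Lambda(-t,t+1)\leq D_\Lambda(0,t+1)+D_\Lambda(1,t+1)-\frac12D_\Lambda(0,1)+\frac{\|f\|_2^2}{2K}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
In each case, let $\vartheta$ be the reflection in the statement. Since $f\geq0$, the functions $F_s$ are increasing.

$i)$ Let $\zeta$ be the restriction of $n$ to the layer $s=0$. This layer is fixed pointwise by $\vartheta$, so the conditional law given $\zeta$ is invariant under $\vartheta$. It is log-supermodular in the remaining coordinates, hence positively associated. Apply Lemma \ref{lem:reflection} with $F=F_t$ and $Y=F_0$.

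$ii)$ For each $y$ with $(0,y)\in\Lambda$, let $\xi_y$ be a standard Gaussian variable, independent of everything else, and set
\[
\zeta_y=\sqrt K\,\big(n_{(0,y)}+n_{(1,y)}\big)+\xi_y .
\]
We use Bayes' formula and the identity $n_x^2=n_x$. The conditional law of $n$ given $\zeta$ is then proportional to
\[
\mu(n)\prod_y\exp\Big(-Kn_{(0,y)}n_{(1,y)}+\big(\sqrt K\zeta_y-\tfrac K2\big)\big(n_{(0,y)}+n_{(1,y)}\big)\Big).
\]
The product removes the coupling $K$ from the edges between the layers $0$ and $1$ and adds single-site fields. As $\mu$ is $K$-ferromagnetic, the result is log-supermodular. It is invariant under $\vartheta$, which exchanges $(0,y)$ and $(1,y)$. We may therefore apply Lemma \ref{lem:reflection} with $F=F_{t+1}$ and
\[
Y=\frac1{2\sqrt K}\sum_yf(y)\zeta_y=\frac{F_0+F_1}2+\frac1{2\sqrt K}\sum_yf(y)\xi_y .
\]
Since $\xi$ is centred and independent of $n$, this gives
\[
D_\Lambda(-t,t+1)\leq2\,\E\Big[\Big(F_{t+1}-\frac{F_0+F_1}2\Big)^2\Big]+\frac{\|f\|_2^2}{2K}.
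\]
The claim follows from the identity $2\big(a-\frac{a_0+a_1}2\big)^2=(a-a_0)^2+(a-a_1)^2-\frac12(a_0-a_1)^2$.
\end{proof}

\section{The infrared bound}\label{sec:IR}

We state the bound for an arbitrary family of $K$-ferromagnetic measures, since it will be used again in Section \ref{sec:general}. Part $i)$ says that $t\mapsto F_t$ moves at most diffusively. For a reversible Markov chain, this is the Markov type inequality of Ball \cite{Ball}, but our layers do not form a Markov chain.

\begin{proposition}\label{prop:IR}
For each box $\Lambda\subset\Z^d$, let $\mu_\Lambda$ be a $K$-ferromagnetic measure. Suppose that as $\Lambda\uparrow\Z^d$, the means of the $n_x$ converge to a constant and their covariances converge to a translation invariant function $\Gamma(x,y)$. For finitely supported $u$, set $\|u\|_\Gamma^2=\sum_{x,y}u(x)u(y)\Gamma(x,y)$.
\begin{enumerate}
\item[$i)$] For every finitely supported $f\geq0$ and every $t\geq1$, we have $\|f_t-f_0\|_\Gamma^2\leq t\|f\|_2^2/K$. The same holds in every coordinate direction.
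\item[$ii)$] If $d\geq3$ and $\Gamma(0,x)\to0$ as $|x|\to\infty$, then $\sum_{x\in\Lambda_L}\Gamma(0,x)\leq C_dL^2/K$ for all $L\geq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
As a limit of covariances, $\Gamma$ is positive semidefinite, so $\|\cdot\|_\Gamma$ is a seminorm. By the FKG inequality, $\Gamma\geq0$.

$i)$ Put $D(t)=\|f_t-f_0\|^2_\Gamma$ and $c=\|f\|_2^2/K$. By assumption, $D_\Lambda(s,s')\to D(|s-s'|)$ along every sequence of boxes increasing to $\Z^d$. We may choose such a sequence to have either of the two symmetries in Proposition \ref{prop:finite}. Hence, for all $t\geq0$,
\begin{align}
D(2t)&\leq2D(t),\label{eq:even}\\
D(2t+1)&\leq D(t+1)+D(t)-\tfrac12D(1)+\tfrac12c.\label{eq:odd}
\end{align}
Since $D(0)=0$, the case $t=0$ of \eqref{eq:odd} gives $D(1)\leq c$.

We claim that $D(t)\leq(t-1)c+D(1)$ for all $t\geq1$, which implies that $D(t)\leq ct$. The claim is trivial for $t=1$. For $t\geq1$, induction and the bound $D(1)\leq c$ give
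\begin{align*}
D(2t)&\leq(2t-2)c+2D(1)\leq(2t-1)c+D(1),\\
D(2t+1)&\leq\big(2t-\tfrac12\big)c+\tfrac32D(1)\leq2tc+D(1).
\end{align*}
This proves the claim. The hypotheses do not distinguish the first coordinate, so the same argument applies to the others.

$ii)$ Let $Q_L=\{0,\dots,L-1\}^d$ and $u_L=L^{-d}\id_{Q_L}$. If $f$ is the indicator of $\{0,\dots,L-1\}^{d-1}$, then
\[
u_L(\cdot-Le_1)-u_L=L^{-d}\sum_{s=0}^{L-1}(f_{s+L}-f_s).
\]
By $i)$ and the triangle inequality, translating $u_L$ by $L$ in a coordinate direction therefore changes it by at most
\[
L^{-d}\cdot L\cdot\sqrt{L\cdot L^{d-1}/K}=K^{-1/2}L^{1-d/2}
\]
in the seminorm $\|\cdot\|_\Gamma$. Now, $u_{2L}$ is the average of the translates of $u_L$ by $L\varepsilon$ for $\varepsilon\in\{0,1\}^d$, and such an $\varepsilon$ has on average $d/2$ non-zero entries. Thus,
\[
\|u_{2L}-u_L\|_\Gamma\leq\tfrac d2K^{-1/2}L^{1-d/2}.
\]
Since $\Gamma$ vanishes at infinity, $\|u_{2^jL}\|_\Gamma\to0$ as $j\to\infty$. For $d\geq3$, we have $\sum_{j\geq0}2^{j(1-d/2)}<4$, and so
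\[
\|u_L\|_\Gamma\leq2dK^{-1/2}L^{1-d/2},\qquad\text{that is,}\qquad\sum_{x,y\in Q_L}\Gamma(x,y)\leq\frac{4d^2}{K}L^{d+2}.
\]
Apply this with $2L$ in place of $L$. Every point of $\Lambda_L$ is a difference of two points of $Q_{2L}$ in at least $L^d$ ways. As $\Gamma\geq0$, the result follows with $C_d=2^{d+4}d^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:IR}]
Let $\mu_\Lambda$ be the law of the red vertices under $\phi^b_\Lambda$. By Lemma \ref{lem:red}, equation \eqref{eq:cov} and Lemma \ref{lem:limit}, Proposition \ref{prop:IR} applies with $K=\frac q{q-1}\beta$ and $\Gamma=\frac{q-1}{q^2}G$. Since $\frac{q^2}{(q-1)K}=\frac q\beta$, this proves $i)$ for $f\geq0$. For general $f$, write $f=f^+-f^-$ and use the triangle inequality together with $(\|f^+\|_2+\|f^-\|_2)^2\leq2\|f\|_2^2$.

For $ii)$, suppose first that $h>0$, $b=1$ or $p<p_c$. Then the cluster of $0$ is almost surely finite on the complement of $A_0$. For $h>0$, this follows from insertion tolerance of the ghost edges. For $b=1$, it holds by definition of $A_0$, and for $h=0$ and $p<p_c$, all clusters are finite. Hence the first term in \eqref{eq:G} tends to $0$ as $|x-y|\to\infty$. So does the second, by mixing. Proposition \ref{prop:IR} $ii)$ now gives the claim.

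The remaining case is $h=0$, $b=0$ and $p=p_c$. For $p<p_c$ and any box $\Lambda\supseteq\Lambda_L$, we have just shown that
\[
\sum_{x\in\Lambda_L}\phi^0_{\Lambda,p}[0\cc x]\leq\sum_{x\in\Lambda_L}\phi^0_{p,q,0}[0\cc x]\leq C_d\frac q\beta L^2 .
\]
The left-hand side is continuous in $p$. Let $p\uparrow p_c$, and then let $\Lambda\uparrow\Z^d$ using Lemma \ref{lem:limit}.
\end{proof}

\section{Absence of percolation at criticality}\label{sec:critical}

In this section, $d\geq3$, $q\geq2$ and $\phi=\phi^0_{p_c,q,0}$. Constants depend only on $d$ and $q$. The infrared bound shows that a single cluster occupies only a small fraction of a large box. To conclude, we need to know that few large clusters meet the box, and this is provided by the counting argument of Burton and Keane \cite{BK} in quantitative form.

Fix integers $1\leq\ell\leq m$. Call a cluster \emph{long} if it is not contained in any translate of $\Lambda_m$, and let $N$ be the number of long clusters which meet $Q_\ell=\{0,\dots,\ell-1\}^d$.

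\begin{lemma}\label{lem:three}
There is a constant $C_1>0$ such that $\phi[N\geq3]\leq e^{C_1\ell}/m$.
\end{lemma}

\begin{proof}
Choose at least $(m/\ell)^d$ disjoint translates of $Q_\ell$ inside $\Lambda_{m-1}$, and call them tiles. Say that a subset $T$ of a tile is \emph{separating} if the open subgraph on $\Lambda_m\setminus T$ has at least three components which meet $\partial\Lambda_m$ and are joined to $T$ by an open edge. Call a tile a \emph{fork} if it contains a separating set $T$ such that the open subgraph on $T$ is connected.

We first check that there are at most $|\partial\Lambda_m|$ forks. Choose one such set $T$ in each fork and contract it to a vertex in the open subgraph on $\Lambda_m$. The chosen sets are disjoint and connected, so each new vertex is still separating. Take a spanning forest of the contracted graph and repeatedly delete leaves which are not in $\partial\Lambda_m$. A new vertex lies on paths of the forest between three points of $\partial\Lambda_m$ in three different components of its complement, so it retains degree at least three. In a finite forest, the number of vertices of degree at least three is at most the number of leaves, and all remaining leaves are in $\partial\Lambda_m$.

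Next, fix a tile and three vertices $x_1,x_2,x_3$ in it. Let $\gamma$ be the union of shortest lattice paths from $x_1$ to $x_2$ and from $x_1$ to $x_3$. It lies in the tile and has at most $2d\ell$ edges. Let $T$ be its vertex set. Suppose that the $x_i$ belong to three distinct long clusters. Then each $x_i$ is joined to $\partial\Lambda_m$ by an open path in $\Lambda_m$, and the portions of these paths after their last visits to $T$ show that $T$ is separating. The event that $T$ is separating does not depend on the edges of $\gamma$. If, in addition, these edges are open, then the tile is a fork. With $a=p_c/(p_c+q(1-p_c))$, insertion tolerance and a union bound over $x_1,x_2,x_3$ give
\[
\phi[N\geq3]\leq\ell^{3d}a^{-2d\ell}\,\phi[\text{the tile is a fork}].
\]
Summing over the tiles, we obtain $(m/\ell)^d\phi[N\geq3]\leq\ell^{3d}a^{-2d\ell}|\partial\Lambda_m|$. Since $|\partial\Lambda_m|\leq2d(3m)^{d-1}$, the lemma follows.
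\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first bound is Theorem \ref{thm:IR} $ii)$ with $h=0$, $b=0$ and $p=p_c$. For the second, let $S$ be the largest number of vertices which a single cluster has in $Q_\ell$. By the first bound,
\[
\E[S^2]\leq\sum_{x,y\in Q_\ell}\phi[x\cc y]\leq C\ell^{d+2}.
\]
If $x$ is connected to $x+\partial\Lambda_{2m+1}$, then its cluster is long. On the event $\{N\leq2\}$, at most $2S$ vertices of $Q_\ell$ belong to long clusters. By translation invariance and Lemma \ref{lem:three},
\[
\phi[0\cc\partial\Lambda_{2m+1}]\leq\frac{2\E[S]}{\ell^d}+\phi[N\geq3]\leq2\sqrt C\,\ell^{1-d/2}+\frac{e^{C_1\ell}}m .
\]
For large $m$, choose $\ell=\lfloor\log m/(2C_1)\rfloor$. This gives the second bound, and letting $m\to\infty$ gives $\theta^0(p_c,q)=0$.
\end{proof}

\section{General couplings and other fields}\label{sec:general}

We turn to the model \eqref{eq:general}. Say that a function $v:\mathbb N\to[1,\infty)$ is \emph{admissible} if it is non-increasing and log-convex. For $2\leq r\leq q$, both $w$ and $w-1$ are admissible, being sums of two exponentials with non-negative coefficients and bounded below by $1$.

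Consider the model with an admissible cluster weight $v$. Given all other edges, the odds for the edge $\{x,y\}$ to be open are $e^{\beta J(x-y)}-1$ if its end-points are already connected. If they lie in different clusters of sizes $s$ and $s'$, these odds are multiplied by
\[
\frac{v(s+s')}{v(s)v(s')}.
\]
This factor is at most $1$ because $v$ is non-increasing and at least $1$. It is non-decreasing in $s$ and $s'$ by log-convexity. The odds are thus increasing in the configuration. By Holley's criterion \cite[Chapter 2]{Gri06}, the model is positively associated and increases stochastically with $\beta$ and with the vertex set (see also \cite{BBCK}). Moreover, the law inside a box given the other edges dominates the free measure of the box. As in Section \ref{sec:prelim}, it follows that the free measures for the weight $w$ increase to a translation invariant, mixing limit $\psi_{\beta,h}$. For $v=w$, the factor above is at least $r/q^2$. Hence $\psi_{\beta,h}$ is insertion tolerant, and comparison with independent percolation gives $0<\beta_c(h)<\infty$.

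\begin{proof}[Proof of Theorem \ref{thm:general}]
In a box $\Lambda$, colour each cluster $C$ red with probability $1/w(|C|)$, independently. Red clusters then have weight $1$ and blue clusters have weight $w(|C|)-1$. As in the proof of Lemma \ref{lem:red}, the law of the red vertices is proportional to
\[
\exp\Big(\beta\sum_{\{x,y\}\subseteq\Lambda}J(x-y)n_xn_y\Big)\,W(\{x\mid n_x=0\}),
\]
where $W$ is now the partition function for the cluster weight $w-1$. Equation \eqref{eq:increment} holds with the numerator $w(1)-1$. Since $w-1$ is admissible, $W$ is log-supermodular. The red vertices are therefore $K$-ferromagnetic with $K=\beta\min_iJ(e_i)$.

Let $C_x$ be the cluster of $x$ and put $\rho_x=1/w(|C_x|)\in[\frac1q,\frac12]$, where $w(\infty)=\lim_{s\to\infty}w(s)$. Then
\[
\E[n_x\mid\omega]=\rho_x,\qquad
\E[n_xn_y\mid\omega]=\begin{cases}\rho_x&\text{if }x\cc y,\\ \rho_x\rho_y&\text{otherwise.}\end{cases}
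\]
Both are increasing functions of $\omega$, and both are increasing limits of their values on the restrictions of $\omega$ to boxes. The proof of Lemma \ref{lem:limit} for $b=0$ shows that their expectations converge as $\Lambda\uparrow\Z^d$. Thus Proposition \ref{prop:IR} applies with
\[
\Gamma(x,y)=\Cov(\rho_x,\rho_y)+\E\big[\id_{\{x\cc y\}}\rho_x(1-\rho_x)\big]\geq\frac1{2q}\psi_{\beta,h}[x\cc y],
\]
where the expectations are taken under $\psi_{\beta,h}$ and the inequality uses positive association.

For $\beta<\beta_c(h)$, all clusters are finite. Together with mixing, this shows that $\Gamma$ vanishes at infinity. Consequently,
\[
\sum_{x\in\Lambda_L}\psi_{\beta,h}[0\cc x]\leq\frac{2qC_d}{\beta\min_iJ(e_i)}L^2 .
\]
The finite-volume argument at the end of the proof of Theorem \ref{thm:IR} extends this bound to $\beta=\beta_c(h)$.

Finally, a translation invariant, insertion tolerant measure on the pairs $\{x,y\}$ with $J(x-y)>0$ has at most one infinite cluster \cite{GKN}. By positive association, $\psi_{\beta,h}[0\cc x]\geq\psi_{\beta,h}[0\cc\infty]^2$ for all $x$. As $d\geq3$, letting $L\to\infty$ proves the theorem.
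\end{proof}

\section{Outlook}\label{sec:outlook}

We close with two problems which our method does not resolve.

\subsection*{The Kert\'esz line of a field favouring one colour}

In the model of \cite{HK} with $h>0$, large clusters are joined to the ghost with overwhelming probability, and so they are nearly all red. The colouring then no longer reveals whether two large clusters are the same. Theorem \ref{thm:IR} holds at every point of the Kert\'esz line, but it controls the fluctuations of the magnetisation and not percolation in $\Z^d$. In the notation of \eqref{eq:general}, Theorem \ref{thm:general} requires $w\geq2$, whereas here $w$ decreases to $1$. We nevertheless expect its conclusion to hold.

\begin{conjecture}
Let $p_c(q,h)$ be the Kert\'esz line of \cite{HK}. For all $d\geq2$, $q>1$ and $h>0$, we have $\phi^0_{p_c(q,h),q,h}[0\cc\infty]=0$.
\end{conjecture}

This would extend the equivalence in Corollary \ref{cor:main} to the whole line. A proof might combine Theorem \ref{thm:IR} with the separation inequality of \cite{WY2}, which treats cluster weights below $2$.

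\subsection*{Pointwise bounds}

For integer $q$, the infrared bound holds pointwise in Fourier space. Our bound is averaged over one component of the momentum, because Lemma \ref{lem:reflection} requires the observable on each side of the plane to be increasing. It is natural to ask whether the averaging can be removed.

\begin{conjecture}
For $d\geq3$ and real $q\geq2$, there is a constant $C$ such that $\phi^0_{p_c,q,0}[0\cc x]\leq C|x|^{2-d}$ for all $x\neq0$.
\end{conjecture}

By Theorem \ref{thm:main}, it would suffice to prove the monotonicity inequalities of Messager and Miracle-Sol\'e \cite{MMS} for the two-point function at non-integer $q\geq2$.

\end{document}
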